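\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\G{\mathbb{G}}
\def\EE{\mathbb{E}}
\def\E{\mathcal{E}}
\def\Fc{\mathcal{F}}
\def\Hc{\mathcal{H}}
\def\Lc{\mathcal{L}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\Ol{\mathcal{O}}
\def\T{\mathcal{T}}
\def\V{\mathcal{V}}
\def\W{\mathcal{W}}
\def\X{\mathcal{X}}
\def\Fl{\mathscr{F}\ell}
\def\g{\mathfrak{g}}
\def\q{\mathfrak{q}}
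\def\uu{\mathfrak{u}}
\def\dR{\mathrm{dR}}
\def\gr{\mathrm{gr}}
\def\pr{\mathrm{pr}}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}
\def\GL{\mathrm{GL}}
\def\Gys{\mathrm{Gys}}
\def\Car{\mathrm{Car}}
\def\Tr{\mathrm{Tr}}
\def\kk{\mathbf{k}}
\def\lan{\langle}
\def\ran{\rangle}
\def\ra{\rightarrow}
\def\lra{\longrightarrow}
\def\ov{\overline}

\begin{document}

\title[Frobenius and Ekedahl-Oort strata]{Crystalline Frobenius and Ekedahl-Oort strata of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the crystalline Frobenius on the mod $p$ de Rham cohomology of Shimura varieties, in the Fontaine-Laffaille range, from the universal de Rham $F$-gauge. Modulo the first step of the Hodge filtration, its restriction to the BGG summand of index $w$ is a Gysin map from the Ekedahl-Oort flag stratum of the same index $w$. In particular, the cup product of a holomorphic form with the Frobenius of another is an explicit sum over the superspecial points. As an application, we construct companion forms for ordinary Siegel modular forms of every degree.
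\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hodge theory modulo $p$ enters the study of a Shimura variety in two ways. The abelian varieties which it parametrizes have Hodge and conjugate filtrations, and these stratify the special fiber. The cohomology of the special fiber itself has two such filtrations, and these reflect the ramification at $p$ of the associated Galois representations. In this paper we compute the second structure from the first.\\

Let $p>2$ be a prime. Let $X$ be the special fiber of a proper Shimura variety of Hodge type with hyperspecial level at $p$, or of a smooth toroidal compactification of a Siegel modular variety of level prime to $p$. Let $d=\dim X$, and let $G/\F_p$ be the underlying reductive group. The Ekedahl-Oort strata of $X$ are indexed by a set ${}^JW$ of minimal coset representatives in the Weyl group, cf. \cite{MW, Zha}.

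Let $V$ be an absolutely simple representation of $G$ with $p$-small highest weight $\lambda$, and let $\V$ be the associated flat bundle. We normalize its Hodge weights to run from $0$ to $m$, and we assume throughout that
\begin{equation}\label{eq range} n:=m+d\leq p-2. \end{equation}
Let $C^\bullet$ be the Hodge filtration. The dual BGG complex (\cite{PT, LP}) gives a decomposition
\[ \gr_CH^i_{\dR}(X,\V)=\bigoplus_{w\in{}^JW}H^{i-\ell(w)}(X,\W_w)\]
for certain automorphic vector bundles $\W_w$. By Faltings \cite{Fal}, the divided crystalline Frobenius is a $p$-linear bijection
\[\varphi: \gr_CH^i_{\dR}(X,\V)\lra H^i_{\dR}(X,\V).\]
The pair $(C^\bullet,\varphi)$ is a Fontaine-Laffaille module. It determines the mod $p$ \'etale cohomology of the generic fiber as a local Galois representation. It also determines an $F$-zip, with conjugate filtration $D_a=\varphi(\bigoplus_{b\leq a}\gr_C^b)$.\\

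In \cite{Shen}, Shen asked how the Ekedahl-Oort stratification is related to this $F$-zip, and drew attention to the fact that ${}^JW$ occurs on both sides. He constructed the universal de Rham $F$-gauge with $G$-structure on $X$, and in the PEL case he described the graded pieces of $C^\bullet$ and $D_\bullet$ by the dual BGG complex. That description involves no strata, and it leaves open the relative position of the two filtrations. Our first main result is a formula for $\varphi$ in which the two occurrences of ${}^JW$ are matched.

To state it, let $Q\subset G$ be the parabolic subgroup which stabilizes the conjugate filtration. The $F$-gauge provides a $Q$-torsor on $X$ with a flat connection. The Frobenius pullback $F^\ast\W_w$ is the flat bundle attached to a simple $Q$-module $M_w$. Let $\pi:Y\ra X$ be the flag space of Ekedahl-van der Geer \cite{EG} and Goldring-Koskivirta \cite{GK}, which parametrizes the Borel subgroups refining the Hodge filtration. Their position relative to the conjugate filtration defines closed strata
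\[Z_w\subset Y\quad (w\in{}^JW),\qquad \mathrm{codim}\,Z_w=\ell(w).\]
Finally, $H^i_{\dR}(X,\V)/C^1=H^i(Y,\Lc)$ for an automorphic line bundle $\Lc$ on $Y$.

\begin{theorem}[Theorems \ref{thm Frobenius} and \ref{thm Gysin}]\label{thm intro 1}
Let $w\in{}^JW$ and $x\in H^{i-\ell(w)}(X,\W_w)$.
\begin{enumerate}
\item The space $\Ext_Q^{\ell(w)}(M_w,V)$ is a line, and for an explicit generator $\kappa_w$ we have
\[\varphi(x)=\kappa_w\cup F^\ast x\quad\text{in }H^i_{\dR}(X,\V).\]
\item There is a Hasse invariant $h_w: F^\ast\W_w|_{Z_w}\ra\Lc\otimes\omega_{Z_w/Y}$, pulled back from a Schubert variety and independent of $x$, such that
\[\varphi(x)\equiv\Gys_{Z_w}\big(h_w(F^\ast x|_{Z_w})\big)\mod C^1,\]
where $\Gys_{Z_w}:H^{i-\ell(w)}(Z_w,\Lc\otimes\omega_{Z_w/Y})\ra H^i(Y,\Lc)$ is the Gysin map.
\end{enumerate}
\end{theorem}

The definition of $\varphi$ uses the integral model, whereas the right hand side of (1) uses only the special fiber and its de Rham $F$-gauge. By (2), the conjugate filtration induces on $H^i_{\dR}/C^1$ the filtration by the images of the Gysin maps from the strata (Corollary \ref{cor zip}).\\

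Suppose that the Hodge and conjugate parabolics have the same type. This holds for Siegel varieties, and for unitary groups of imaginary quadratic fields at inert primes. Then the minimal Ekedahl-Oort stratum is the finite set $X^{\mathrm{ssp}}$ of superspecial points, where the two parabolics coincide. Let $f\in C^nH^d_{\dR}(X,\V)$ and $f'\in C^nH^d_{\dR}(X,\V^\vee)$; these are holomorphic automorphic forms. At a superspecial point $x$, the values $F^\ast f(x)$ and $f'(x)$ lie in canonically dual vector spaces. The deepest stratum gives a mod $p$ analogue of the integral formula for the Petersson product, with Frobenius in place of complex conjugation.

\begin{theorem}[Theorem \ref{thm Petersson}]\label{thm intro 2}
If $f'$ is cuspidal (a void condition for a proper Shimura variety), then
\[\lan\varphi(f),f'\ran_{\dR}=\pm\prod_{\alpha}\lan\lambda^\ast+\rho,\alpha^\vee\ran^{-1}\sum_{x\in X^{\mathrm{ssp}}(\ov\F_p)}\lan F^\ast f(x),f'(x)\ran_x.\]
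Here $\alpha$ runs through the roots in the unipotent radical of $Q$, and $\lambda^\ast$ is the highest weight of $V^\vee$.
\end{theorem}

The strata of codimension one give companion forms. Let $g\geq2$ and let $\kk=(k_1\geq\dots\geq k_g)$ be a weight with $k_g\geq g+1$. In the Siegel case $n=\sum_i(k_i-i)$. Put $b=n-(k_g-g)$, and let $\varepsilon$ be the mod $p$ cyclotomic character.

\begin{theorem}[Theorem \ref{thm companion}]\label{thm intro 3}
Let $f$ be an ordinary mod $p$ Siegel eigenform of degree $g$, level $N$ and weight $\kk$, with $n\leq p-2$. Let $\ov r$ be the representation of $\mathrm{Gal}(\ov\Q_p/\Q_p)$ attached to a Fontaine-Laffaille submodule of $H^d_{\dR}$ containing $f$, for instance its Hecke eigenspace. Suppose that $\ov r$ has a subrepresentation $\ov r{}'$ with Fontaine-Laffaille weights $<b$, such that inertia acts on $\ov r/\ov r{}'$ by a direct sum of copies of $\varepsilon^{-n}$ and $\varepsilon^{-b}$. Then there is a holomorphic mod $p$ eigenform of level $N$ and weight
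\[\kk'=(k_1+p-1,\ \dots,\ k_{g-1}+p-1,\ p-1+2g-k_g)\]
whose Hecke eigenvalues are those of $f$ twisted by the $(g-k_g)$-th power of the similitude.
\end{theorem}

More precisely, we construct from $f$ a nonzero form of weight $\kk'$ on the non-ordinary divisor. It extends to $X$ if and only if one BGG component of $\varphi^{-1}(f)$ vanishes.\\

For modular curves, formulas of the type of Theorem \ref{thm intro 2} go back to Coleman \cite{Col} and Coleman-Voloch \cite{CV}. The companion forms theorem for $g=1$ is due to Gross \cite{Gro} and Coleman-Voloch, and Faltings-Jordan \cite{FJ} gave a crystalline proof. For $g=2$, companion forms were conjectured by Herzig-Tilouine \cite{HT}. Tilouine \cite{Til} extended the method of Faltings-Jordan to this case under additional hypotheses, by solving a differential equation on the ordinary locus. Gee-Geraghty \cite{GG} used automorphy lifting to treat $\mathrm{GSp}_4$ and unitary groups. They obtain all the ordinary companion weights, with no bound on the weight, assuming that the residual representation has big image. Theorem \ref{thm intro 3} gives one companion weight, under the bound \eqref{eq range}. On the other hand it holds for every $g$, and it assumes nothing about the global Galois representation or about lifting $f$ to characteristic zero. For recent work on mod $p$ de Rham cohomology and Serre weights, see Ortiz \cite{Ort}.\\

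The proof of Theorem \ref{thm intro 1} starts from the following observation. Since the Kodaira-Spencer map is an isomorphism, the local liftings of Frobenius modulo $p^2$ are the same as the splittings of the conjugate filtration. For curves this is part of Mochizuki's theory \cite{Moc}. The resolution which Ogus-Vologodsky \cite{OV} build from the torsor of Frobenius liftings therefore comes from a complex of $Q$-modules. This gives (1). For (2), we show that $\kappa_w$ and a Gysin class on a Schubert variety are both nonzero, so that they are proportional. Our model here is Kempf's realization of the dual BGG resolution by local cohomology \cite{Kem}.

We note two limitations. Part (2) localizes $\varphi$ only modulo $C^1$, although part (1) determines all of it. Also, the strata $Z_w$ live on $Y$. Their images are closed unions of Ekedahl-Oort strata, but in general they have codimension smaller than $\ell(w)$, cf. Remark \ref{rmk strata}.\\

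The paper is organized as follows. Section 2 fixes notation and recalls Faltings' Frobenius. Section 3 is group theoretic: we define the classes $\kappa_w$ and compare them with Gysin classes. In section 4 we transfer these results to $X$ and prove Theorems \ref{thm intro 1} and \ref{thm intro 2}. Section 5 treats companion forms.

\section{Preliminaries}

Let $k$ be a perfect field of characteristic $p>2$. We write $F$ for the absolute Frobenius of a $k$-scheme, and $(\cdot)^{(p)}$ for base change along the Frobenius of $k$. The signs written $\pm$ below depend only on conventions for complexes.

\subsection{Groups and weights}\label{subsection groups}
Let $G/\F_p$ be a connected reductive group which splits over $k$, and $\mu$ a minuscule cocharacter of $G_k$. Let $P_\pm=L\ltimes U_\pm$ be the associated parabolic subgroups, where $\uu_\pm=\mathrm{Lie}\,U_\pm$ has weight $\pm1$. Put
\[Q=P_-^{(p)},\quad L'=L^{(p)},\quad U=U_-^{(p)},\quad \uu=\mathrm{Lie}\,U,\quad d=\dim U.\]
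The group $U$ is a vector group, with an $L'$-equivariant isomorphism $\exp:\uu\ra U$. A $Q$-module $M$ is graded by $\mu^{(p)}$. We call the degrees \emph{Hodge weights}, and we allow a shift of all of them by a constant. As $\uu$ lowers Hodge weights by one, the part $M_{\leq a}$ of Hodge weights $\leq a$ is a submodule.

Choose a split maximal torus $T\subset L'$ and a Borel subgroup $T\subset B\subset Q$. The roots of $B$ are the positive ones, $\rho$ is their half sum, and $w\cdot\nu=w(\nu+\rho)-\rho$. Let $W$ be the Weyl group, $w_0$ its longest element, $J$ the set of simple roots of $L'$, and ${}^JW$ the set of shortest representatives\footnote{One often takes for $J$ the type of $P_+$ instead. Frobenius and conjugation by $w_0$ give a length preserving bijection between the two index sets.} of $W_J\backslash W$.

Let $V$ be a representation of $G$ over $\F_p$ which is absolutely simple of highest weight $\lambda$; we extend its scalars to $k$ without change of notation. Assume that $\lambda$ is $p$-small, that is $\lan\lambda+\rho,\alpha^\vee\ran\leq p$ for all roots $\alpha$. Put $\lambda^\ast=-w_0\lambda$. We shift the Hodge weights of $V$, and those of $V^\vee$, so that the smallest is $0$ and the largest is $m$. We assume \eqref{eq range}.

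Let $C^\bullet(\uu,V)=\wedge^\bullet\uu^\vee\otimes V$ be the standard cochain complex. We regard it as a complex of $Q$-modules on which $U$ acts trivially. Its Hodge weights lie in $[0,n]$. Kostant's theorem \cite{Kos} holds in the following form.

\begin{theorem}[\cite{PT}, \cite{LP} Theorem 5.2]\label{thm Kostant}
There is a quasi-isomorphic embedding of complexes of $L'$-modules
\[\bigoplus_{w\in{}^JW}M_w[-\ell(w)]\lra C^\bullet(\uu,V),\]
where $M_w$ is the Weyl module for $L'$ of highest weight $w\cdot\lambda$. Each $M_w$ is simple.
\end{theorem}

Let $a_w$ be the Hodge weight of $M_w$. Then $a_e=0$ and $a_w>0$ for $w\neq e$. For a simple reflection $s=s_\alpha$ with $\alpha\notin J$, we have $a_s=\lan\lambda,\alpha^\vee\ran+1\leq m+1$.

\subsection{The universal de Rham $F$-gauge}\label{subsection Shimura}
Let $\X$ be one of the following smooth proper schemes over the Witt ring of $k$, and $X$ its special fiber.
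\begin{itemize}
\item[(a)] The integral canonical model \cite{Kis} of a proper Shimura variety of Hodge type, with sufficiently small level which is hyperspecial at $p$. Here $k=\ov\F_p$.
\item[(b)] A smooth projective toroidal compactification \cite{FC} of the Siegel modular variety of degree $g$ and principal level $N\geq3$ prime to $p$, whose boundary has simple normal crossings. Here $k=\F_p$.
\end{itemize}
In case (b), differential forms, the tangent sheaf $\T$, connections, Frobenius liftings and PD envelopes are all logarithmic along the boundary.

Let $\Hc$ be the first de Rham cohomology of the universal abelian scheme, canonically extended in case (b). With its Hodge tensors it defines the universal de Rham $F$-gauge with $(G,\mu)$-structure, cf. \cite{Shen} section 4, and \cite{FC} Chapter VI for the boundary. Thus we have a $G$-torsor $I$ on $X$ with a flat connection, a $P_+$-torsor $I_+\subset I$, a horizontal $Q$-torsor $I_-\subset I$, and an isomorphism $F^\ast I_L\simeq I_-/U$, where $I_L=I_+/U_+$. The Kodaira-Spencer map
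\begin{equation}\label{eq KS}\T\lra I_L\times^L\uu_-\end{equation}
is an isomorphism (\cite{Kis} 1.5 and 2.3, \cite{FC} Chapter IV).

We use two exact tensor functors on finite dimensional $Q$-modules $M$.
\begin{itemize}
\item $\Fc(M)=I_-\times^QM$ is a flat vector bundle.
\item Write $M=M_0^{(p)}$ for a $P_-$-module $M_0$. Then $\E(M)=I_L\times^LM_0$ is a graded Higgs bundle, on which $\T$ acts through \eqref{eq KS}.
\end{itemize}
If $U$ acts trivially on $M$, then $\Fc(M)=F^\ast\E(M)$ with its canonical connection. Put $\V=\Fc(V)$ and $\W_w=\E(M_w)$. We have $\E(V)=\gr_C\V$ and $\E(\uu^\vee)=\Omega^1$. Hence
\[\gr_CDR(\V)=\E(C^\bullet(\uu,V))\simeq\bigoplus_{w\in{}^JW}\W_w[-\ell(w)],\qquad \W_e=\V/C^1\V.\]

\subsection{Fontaine modules and their cohomology}\label{subsection Fontaine}
A local lifting $\phi$ of $F$ to the formal completion of $\X$ defines $\zeta_\phi=d\phi/p\in\Omega^1\otimes F^\ast\T$. Two liftings define $u_{\phi,\phi'}=(\phi'-\phi)/p\in F^\ast\T$. Let $E$ be a graded Higgs bundle with weights in $[0,p-2]$, whose Higgs field lowers weights by one. The flat bundle $C^{-1}(E)$ is obtained by gluing the local flat bundles $(F^\ast E,\nabla^{can}+\zeta_\phi)$ by the truncated exponentials of the $u_{\phi,\phi'}$, cf. \cite{Fal} section II. It is the inverse Cartier transform of \cite{OV}, up to the sign of the Higgs field (\cite{LSZ}).

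\begin{lemma}\label{lemma Cartier}
For $Q$-modules $M$ with Hodge weights in $[0,p-2]$, there is a functorial isomorphism of flat bundles $C^{-1}\E(M)\simeq\Fc(M)$.
\end{lemma}
\begin{proof}
A lifting $\phi$ gives a divided Frobenius $\Phi_\phi:F^\ast\gr_C\Hc\simeq\Hc$. To compute it, split the Hodge filtration over $\X$, \'etale locally, by a cocharacter $\mu'$ which fixes the Hodge tensors. Then $\Phi_\phi$ is the reduction of the composite of $\phi^\ast\mu'(p)^{-1}$ with the crystalline Frobenius. Both factors preserve the tensors. So $\Phi_\phi$ defines an $L'$-equivariant section $F^\ast I_L\ra I_-$ of $I_-\ra I_-/U$.

The crystalline Frobenius is horizontal, and its dependence on $\phi$ is given by Taylor's formula. As $p>2$, these two facts give
\[\Phi_\phi^{-1}\circ\nabla\circ\Phi_\phi=\nabla^{can}+\zeta_\phi,\qquad \Phi_{\phi'}=\Phi_\phi\circ(1+u_{\phi,\phi'}).\]
Here $F^\ast\T=F^\ast I_L\times^{L'}\uu$, and $1+u$ is the action of $\exp(u)\in U$. Since $\Hc$ comes from a faithful representation, the same formulas hold for the torsor $I_-$, with $\exp(u_{\phi,\phi'})$ in place of $1+u_{\phi,\phi'}$. On $M$ the $i$-th divided power of $u$ lowers Hodge weights by $i$, so it vanishes for $i\geq p-1$. Hence $\exp(u)$ acts on $M$ by the truncated exponential.
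\end{proof}

In particular $C^{-1}(\gr_C\V)\simeq\V$. This is the Fontaine module structure of $\V$.

We recall how it gives a Frobenius on cohomology. Let $\N$ be a quasi-coherent module with a quasi-nilpotent flat connection and a Griffiths transverse filtration $\N=C^0\supset C^1\supset\cdots$ whose graded pieces are vector bundles. There is a morphism in the derived category of $\Ol_X$-modules
\[\varphi_\N:\gr_C^{\leq n}DR(\N)\lra F_\ast DR\big(C^{-1}(\gr_C^{\leq n}\N)\big).\]
To define it, cover $\X$ by opens with Frobenius liftings, embed their intersections in their products, and compute both sides by the \v{C}ech-de Rham complexes of the PD envelopes. Let $\phi$ be the product of the liftings and $\mathcal{J}$ the PD ideal. For $y\in\mathcal{J}^{[i]}$, $e\in C^a\N$ with class $\bar e\in\gr_C^a\N$, and a $j$-form $\eta$, with $i+a+j\leq n$, the map is
\[y\otimes e\otimes\eta\longmapsto p^{-i}\phi(y)\otimes F^\ast\bar e\otimes p^{-j}\phi^\ast\eta.\]
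We use two features of this formula. It is functorial in $\N$ at the level of complexes, and it sends a section $\bar e$ killed by the Higgs field to the horizontal section $F^\ast\bar e$. For $\N=\V$ it gives
\[\varphi:\gr_CDR(\V)\lra F_\ast DR(\V).\]

\begin{theorem}[\cite{Fal} Theorem 4.1 and its logarithmic variant]
The Hodge-de Rham spectral sequence of $\V$ degenerates, and $\varphi$ induces $p$-linear bijections $\gr_CH^i_{\dR}(X,\V)\ra H^i_{\dR}(X,\V)$.
\end{theorem}

For the trivial representation, $\varphi$ induces the inverse Cartier isomorphism on cohomology sheaves, as in \cite{DI}.

\section{Kostant classes and Schubert varieties}

In this section we only use the notation of subsection \ref{subsection groups}. For a weight $\nu$, let $\Lc(\nu)=G\times^Bk_{-\nu}$ be the associated line bundle on $G/B$. Put $\Lc=\Lc(\lambda^\ast)$. Its fiber at a Borel subgroup is the space of coinvariants of $V$ under the unipotent radical, and $R\Gamma(G/B,\Lc)=V$. More generally, since $\lambda$ is $p$-small, the Borel-Weil-Bott theorem (\cite{Jan} II.5.5 and II.5.6) gives
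\begin{equation}\label{eq BWB}R\Gamma(G/B,\Lc(w\cdot\lambda))\simeq V^\vee[-\ell(w)].\end{equation}

\subsection{Kostant classes}\label{subsection Kostant}
Consider the de Rham complex of the affine space $Q/L'\simeq\uu$ with coefficients in $V$,
\[K^\bullet(V)=\Gamma(Q/L',\Omega^\bullet)\otimes V=\Sym(\uu^\vee)\otimes\wedge^\bullet\uu^\vee\otimes V,\]
with the diagonal action of $Q$. By Euler's formula, the part of weight $b$ of the polynomial de Rham complex is exact for $0<b<p$. So $V_{\leq a}\ra K^\bullet(V)_{\leq a}$ is a quasi-isomorphism for $a\leq p-1$. Evaluation at the origin identifies $K^\bullet(V)^U$ with $C^\bullet(\uu,V)$. We get maps of complexes of $Q$-modules
\begin{equation}\label{eq zigzag}C^\bullet(\uu,V)\lra K^\bullet(V)_{\leq n}\stackrel{\sim}{\longleftarrow}V.\end{equation}

\begin{definition}
The Kostant class $\kappa_w\in\Ext_Q^{\ell(w)}(M_w,V)$ is the restriction of \eqref{eq zigzag} to $M_w[-\ell(w)]$.
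\end{definition}

\begin{proposition}\label{prop line}
The space $\Ext_Q^{\ell(w)}(M_w,V)$ has dimension one, and $\kappa_w\neq0$.
\end{proposition}
\begin{proof}
Put $\ell=\ell(w)$. By Kempf's vanishing theorem, $M_w^\vee$ is the derived induction of $k_{-w\cdot\lambda}$ from $B$ to $Q$. With \eqref{eq BWB} we get
\[\Ext^\ell_Q(M_w,V)=H^\ell(B,k_{-w\cdot\lambda}\otimes V)=H^\ell(G,V^\vee[-\ell]\otimes V)=k.\]

For the second assertion we restrict to $H=U\rtimes\G_m$, where $\G_m$ acts through the Hodge weights. Each $K^j(V)$ is induced from $\G_m$, so it is an injective $H$-module. If all Hodge weights of an $H$-module $M$ exceed $a_w$, then so do those of the terms $M\otimes\Ol(U)^{\otimes i}$ of its Hochschild complex, and $\Ext^i_H(M_w,M)=0$ for all $i$. This applies to $K^j(V)/K^j(V)_{\leq n}$. Therefore $K^j(V)_{\leq n}$ is acyclic for $\Hom_H(M_w,-)$, and
\[\Ext_H^\ell(M_w,V)=\Hom_{\G_m}\big(M_w,H^\ell(C^\bullet(\uu,V))\big).\]
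Under this identification $\kappa_w$ becomes the inclusion given by Theorem \ref{thm Kostant}, which is nonzero.
\end{proof}

\subsection{Gysin classes}
For $v\in W$ let $X_v\subset G/B$ be the closure of the cell $BvB/B$. It is normal and Cohen-Macaulay, with dualizing sheaf $\omega_{X_v}\simeq\Lc(-\rho)(-\partial X_v)$, cf. \cite{Ram} and \cite{BK} Chapter 3. The components of $\partial X_v$ have the form $X_{vs_\beta}$ with $\beta>0$ and $v\beta<0$. Since the cell is an affine space, a line bundle on it has a nowhere vanishing section which is unique up to a scalar. For $\Lc(\nu)$, this section has order $\lan\nu,\beta^\vee\ran$ along $X_{vs_\beta}$ by Chevalley's formula. Hence:

\begin{lemma}\label{lemma section}
Suppose that $\lan\nu-\rho,\beta^\vee\ran\geq1$ for all roots $\beta>0$ with $v\beta<0$. Then $\Lc(\nu)\otimes\omega_{X_v}$ has a global section with no zero on the open cell, unique up to a scalar. \qed
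\end{lemma}

For $w\in{}^JW$ put $S_w=X_{ww_0}$. It has codimension $\ell=\ell(w)$, and it is stable under $Q$ because $ww_0$ is the longest element of $W_Jww_0$. Put $\omega_w=\omega_{S_w}\otimes\omega_{G/B}^{-1}$. As $S_w$ is Cohen-Macaulay, $R\mathcal{H}om(\Ol_{S_w},\Ol)=\omega_w[-\ell]$. This gives a $Q$-equivariant Gysin morphism $\Gys:\omega_w\ra\Ol[\ell]$. On the stack $[Q\backslash G/B]$ we have
\begin{equation}\label{eq Ext}\Ext^\ell(M_w\otimes\Ol,\Lc)=\Ext_Q^\ell(M_w,R\Gamma(G/B,\Lc))=\Ext^\ell_Q(M_w,V).\end{equation}

\begin{proposition}\label{prop Gysin}
There is a map of $Q$-modules $h_w:M_w\ra H^0(S_w,\Lc\otimes\omega_w)$ such that $\kappa_w=\Gys\circ h_w$ under \eqref{eq Ext}. It sends a highest weight vector to a section with no zero on the open cell.
\end{proposition}
\begin{proof}
We have $\Lc\otimes\omega_w=\Lc(\lambda^\ast+2\rho)\otimes\omega_{S_w}$, so Lemma \ref{lemma section} gives a section of this sheaf. By uniqueness it is a $B$-eigenvector. Its weight is that of the fiber at the point $ww_0B$. There $\Lc$ has weight $w\lambda$. The weights of the normal space are the negative roots of the form $w\alpha$ with $\alpha>0$, and their sum is $w\rho-\rho$. So the section has weight $w\cdot\lambda$. By the universal property of Weyl modules, it extends to a $Q$-map $h:M_w\ra H^0(S_w,\Lc\otimes\omega_w)$. By Proposition \ref{prop line} it suffices to prove that $\gamma=\Gys\circ h$ is nonzero; then $h_w$ is a nonzero multiple of $h$.

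Restrict $\gamma$ to $B$ and to the highest weight line of $M_w$. Then pull it back along the smooth morphism
\[G/B\lra[B\backslash G/B],\qquad yB\longmapsto y^{-1}w_0.\]
The bundle $\Lc$ becomes trivial and the character $w\cdot\lambda$ becomes $\Lc(-w\cdot\lambda)$. Put $v=w^{-1}$. The inverse image of $S_w$ is the opposite Schubert variety $X^v=\ov{B^-vB}/B$. We obtain a class $\gamma'\in H^\ell(G/B,\Lc(w\cdot\lambda))$. It is the Gysin image of a section on $X^v$ which does not vanish at the point $vB$.

The variety $X_v$ has dimension $\ell$. It meets $X^v$ only at $vB$, where both are smooth and the intersection is transversal. If $\beta>0$ and $v\beta<0$, then
\[\lan-w\cdot\lambda-\rho,\beta^\vee\ran=\lan\lambda+\rho,-v\beta^\vee\ran\geq1.\]
So Lemma \ref{lemma section} gives a section $t$ of $\Lc(-w\cdot\lambda)\otimes\omega_{X_v}$ which does not vanish at $vB$. The product $t\cdot\gamma'|_{X_v}\in H^\ell(X_v,\omega_{X_v})$ is a nonzero multiple of the class of the smooth point $vB$. Its trace is nonzero, so $\gamma'\neq0$.
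\end{proof}

\subsection{The class of top degree}\label{subsection top}
Let $w_1$ be the longest element of ${}^JW$, so that $\ell(w_1)=d$. The coinvariants $V_U$ are identified with the part of $V$ of Hodge weight $m$, and $M_{w_1}=\det\uu^\vee\otimes V_U$. The variety $S_{w_1}=Q/B$ is the fiber of $G/B\ra G/Q$ over the base point. Thus $h_{w_1}$ is a map
\[\det\uu^\vee\otimes V_U\lra\det(\g/\q)\otimes V_U,\]
where $\g=\mathrm{Lie}\,G$ and $\q=\mathrm{Lie}\,Q$. For the roots $\alpha$ of $\uu$, choose root vectors with $[E_\alpha,E_{-\alpha}]=\alpha^\vee$. Define
\[\iota:\det\uu^\vee\stackrel{\sim}{\lra}\det(\g/\q),\quad\bigwedge_\alpha E_\alpha^\vee\mapsto\bigwedge_\alpha E_{-\alpha},\qquad\text{and}\qquad\delta_\lambda=\prod_\alpha\lan\lambda^\ast+\rho,\alpha^\vee\ran.\]
The isomorphism $\iota$ is $Q$-equivariant and independent of the choices.

\begin{proposition}\label{prop constant}
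The integer $\delta_\lambda$ is prime to $p$, and $h_{w_1}=\pm\delta_\lambda^{-1}\,\iota\otimes\mathrm{id}$.
\end{proposition}
\begin{proof}
Let $\mathcal{S}$ be the bundle on $G/Q$ attached to $V_U$, so that $R\Gamma(G/Q,\mathcal{S})=V$. Through $\iota$, the bundle attached to $M_{w_1}^\vee$ is $\mathcal{S}^\vee\otimes\omega_{G/Q}$. By Serre duality,
\[\Ext_Q^d(M_{w_1},V)=\big(H^d(G/Q,\mathcal{S}^\vee\otimes\omega_{G/Q})\otimes V\big)^G=\mathrm{End}_G(V).\]
The class $\Gys\circ(\iota\otimes\mathrm{id})$ corresponds to $\pm\mathrm{id}_V$, since on $G/Q\times G/Q$ it is the class of the diagonal with coefficients in $\mathrm{id}_{\mathcal{S}}$. Let $c\cdot\mathrm{id}_V$ correspond to $\kappa_{w_1}$.

The definition of $c$ makes sense over $\Z_{(p)}$, for the split group and the Weyl lattice. Indeed $K^\bullet(V)_{\leq n}$ is still a resolution, and $M_{w_1}$ is the whole part of Hodge weight $n$ of $C^\bullet(\uu,V)$. So $c$ is the reduction of an element of $\Z_{(p)}$. We compute this element over $\C$.

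On $G/Q$, the complex $K^\bullet(V)$ gives the relative de Rham complex of $G/L'\ra G/Q$ with coefficients in $V$. The fiber over $y$ is the space of parabolic subgroups opposite to $y$. The compact involution $E_\alpha\mapsto-E_{-\alpha}$ gives a smooth section $y\mapsto(y,\bar y)$, with $\bar y$ antiholomorphic in $y$. Pullback along this section maps the relative de Rham resolution to the Dolbeault resolution. The pair $(y,\bar y)$ grades $V$; let $\pr_y\in\mathrm{End}(V)$ be the projector onto Hodge weight $m$. We find
\[c\cdot\mathrm{id}_V=\pm(2\pi i)^{-d}\int_{G/Q}\pr_y\,\mathrm{vol}.\]
Here $\mathrm{vol}$ is invariant under the compact form, and equals $\bigwedge_\alpha dz_\alpha\wedge d\bar z_\alpha$ at the base point, for the coordinates $z_\alpha$ dual to the $E_{-\alpha}$.

Let $\chi$ be a character giving an ample line bundle on $G/Q$. Its invariant Chern form is $\pm(2\pi i)^{-1}\sum_\alpha\lan\chi,\alpha^\vee\ran dz_\alpha\wedge d\bar z_\alpha$. By Weyl's dimension formula, its degree is $d!\prod_\alpha\lan\chi,\alpha^\vee\ran/\lan\rho,\alpha^\vee\ran$. Hence
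\[(2\pi i)^{-d}\int\mathrm{vol}=\pm\prod_\alpha\lan\rho,\alpha^\vee\ran^{-1}.\]
The dual of $V_U$ is the $L'$-module of highest weight $\lambda^\ast$, so the same formula gives $\dim V/\dim V_U=\delta_\lambda/\prod_\alpha\lan\rho,\alpha^\vee\ran$. Taking traces, we get $c=\pm\delta_\lambda^{-1}$. As $c\in\Z_{(p)}$, both assertions follow.
\end{proof}

\section{Frobenius on the cohomology of Shimura varieties}

We return to the variety $X$ of subsection \ref{subsection Shimura}.

\subsection{Frobenius via Kostant classes}
Applying $\Fc$ to $\kappa_w$ gives a morphism $F^\ast\W_w\ra\V[\ell(w)]$ in the derived category of flat modules. We write $\kappa_w\cup(\cdot)$ for the induced map on de Rham cohomology. A class $x\in H^j(X,\W_w)$ has a pullback $F^\ast x\in H^j_{\dR}(X,F^\ast\W_w)$, because pullbacks of sections are horizontal.

\begin{theorem}\label{thm Frobenius}
The morphism $\varphi:\gr_CDR(\V)\ra F_\ast DR(\V)$ is the composite
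\[\E(C^\bullet(\uu,V))\ra F_\ast DR\,\Fc(C^\bullet(\uu,V))\ra F_\ast DR\,\Fc(K^\bullet(V)_{\leq n})\stackrel{\sim}{\leftarrow}F_\ast DR(\V),\]
where the first arrow is $e\mapsto F^\ast e$ and the others come from \eqref{eq zigzag}. In particular $\varphi(x)=\kappa_w\cup F^\ast x$ for all $x\in H^j(X,\W_w)$.
\end{theorem}
\begin{proof}
Let $\mathcal{P}$ be the structure sheaf of the PD envelope of the diagonal of $X$. Consider the linearized de Rham complex
\[\N^\bullet=\V\otimes\mathcal{P}\otimes\Omega^\bullet.\]
Its terms are flat modules through the first projection, and its differential is the one in the second variable. We filter it by the sum of the Hodge filtration, the PD filtration and the degree of forms. The graded ring of $\mathcal{P}$ is the divided power algebra of $\Omega^1$, which agrees with the symmetric algebra in degrees $<p$. For a local coordinate $t$ and $\xi=1\otimes t-t\otimes1$, the connection sends $\xi$ to $-dt$ and the differential sends $\xi$ to $dt$; logarithmic coordinates behave in the same way on graded pieces. Since $\E(\uu^\vee)=\Omega^1$, it follows that
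\[\gr_C^{\leq n}\N^\bullet=\E(K^\bullet(V)_{\leq n})\]
as complexes of graded Higgs bundles under $\gr_C\V=\E(V)$. By Lemma \ref{lemma Cartier}, the functor $C^{-1}$ turns this into the resolution $\V\ra\Fc(K^\bullet(V)_{\leq n})$.

Pullback along the two projections gives two maps of complexes
\[\epsilon_1,\epsilon_2:\gr_CDR(\V)\lra\gr_C^{\leq n}DR(\N^\bullet).\]
The map $\epsilon_1$ is induced by the augmentation $\V\ra\N^\bullet$, so it is a quasi-isomorphism. The map $\epsilon_2$ is the inclusion of $\E(K^\bullet(V)^U)$, which is killed by the Higgs field. Restriction to the diagonal is an $\Ol_X$-linear left inverse of both. Hence $\epsilon_1=\epsilon_2$ in the derived category.

Now apply the two properties of $\varphi_\N$ noted in subsection \ref{subsection Fontaine}. By functoriality, $\varphi_{\N^\bullet}\circ\epsilon_1$ is $\varphi$ followed by the last arrow in the statement. By the formula on sections killed by the Higgs field, $\varphi_{\N^\bullet}\circ\epsilon_2$ is the composite of the first two arrows.
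\end{proof}

\subsection{Localization on strata}
Let $\Fl$ be the variety of parabolic subgroups conjugate to $P_+$. The Hodge filtration defines a $Q$-equivariant map $I_-\ra\Fl$. Its differential, restricted to the horizontal lifts of $\T$, is the isomorphism \eqref{eq KS}. So this map is smooth, and we get a smooth morphism $X\ra[Q\backslash\Fl]$. Put
\[Y=X\times_{[Q\backslash\Fl]}[Q\backslash G/B],\]
with projections $\pi:Y\ra X$ and $\beta:Y\ra[Q\backslash G/B]$. This is the flag space of the introduction. The morphism $\beta$ is smooth, so
\[Z_w=\beta^{-1}([Q\backslash S_w])\]
is normal, Cohen-Macaulay and of pure codimension $\ell(w)$, with $\omega_{Z_w/Y}=\beta^\ast\omega_w$. We keep the notation $\Lc$ and $h_w$ for their pullbacks by $\beta$. The module $M_w$ pulls back to $\pi^\ast F^\ast\W_w$. By the Borel-Weil theorem on the fibers of $\pi$, the map $\pi^\ast\V\ra\Lc$ induces $\W_e=\V/C^1\V\simeq R\pi_\ast\Lc$.

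Let
\[\bar\kappa_w\in\Ext^{\ell(w)}_{\Ol_X}(F^\ast\W_w,\W_e)=\Ext^{\ell(w)}_{\Ol_Y}(\pi^\ast F^\ast\W_w,\Lc)\]
be obtained from $\Fc(\kappa_w)$ by forgetting connections and composing with $\V\ra\W_e$.

\begin{theorem}\label{thm Gysin}
The composite
\[\W_w[-\ell(w)]\stackrel{\varphi}{\lra}F_\ast DR(\V)\lra F_\ast\gr_C^0DR(\V)=F_\ast\W_e\]
is adjoint to $\bar\kappa_w$, and $\bar\kappa_w=\Gys_{Z_w}\circ h_w$. Hence, for $x\in H^{i-\ell(w)}(X,\W_w)$, the image of $\varphi(x)$ in $H^i_{\dR}(X,\V)/C^1=H^i(Y,\Lc)$ is $\Gys_{Z_w}(h_w(F^\ast x|_{Z_w}))$.
\end{theorem}
\begin{proof}
For a complex $\N^\bullet$ of flat modules, the projection $DR(\N^\bullet)\ra\N^\bullet$ onto forms of degree zero is a functorial map of complexes. Apply it to each term in Theorem \ref{thm Frobenius}. This shows that $\W_w[-\ell(w)]\ra F_\ast DR(\V)\ra F_\ast\V$ is adjoint to the morphism of $\Ol_X$-modules underlying $\Fc(\kappa_w)$. The first assertion follows.

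On $Y$, the class $\bar\kappa_w$ is by construction the pullback by $\beta$ of
\[M_w\otimes\Ol\stackrel{\kappa_w}{\lra}V\otimes\Ol[\ell(w)]\lra\Lc[\ell(w)].\]
This is the class which corresponds to $\kappa_w$ under \eqref{eq Ext}, so it equals $\Gys\circ h_w$ by Proposition \ref{prop Gysin}. The Gysin morphism commutes with pullback by the flat morphism $\beta$.
\end{proof}

\begin{corollary}\label{cor zip}
The image of $D_aH^i_{\dR}(X,\V)$ in $H^i_{\dR}(X,\V)/C^1$ is
\[\sum_{a_w\leq a}\Gys_{Z_w}\Big(h_w\big(F^\ast H^{i-\ell(w)}(X,\W_w)|_{Z_w}\big)\Big).\]
For $a=n$ this is all of $H^i(X,\W_e)$. \qed
\end{corollary}

\begin{remark}\label{rmk strata}
The image $\pi(Z_w)$ is a closed Bruhat stratum in the sense of \cite{Wed}, and so a closed union of Ekedahl-Oort strata. Suppose that $S_w$ is the inverse image of a subvariety of $\Fl$; each Bruhat stratum arises from exactly one such $w$. Then $Z_w=\pi^{-1}(\pi(Z_w))$. By the projection formula, $h_w$ is a map $F^\ast\W_w|_{\pi(Z_w)}\ra\W_e\otimes\omega_{\pi(Z_w)/X}$, and Theorem \ref{thm Gysin} holds with the Gysin map of $\pi(Z_w)\subset X$. If $L$ is a torus, then $Y=X$ and the $Z_w$ are exactly the closures of the Ekedahl-Oort strata.
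\end{remark}

\subsection{Superspecial points}
Put $\W_w'=\W_w^\vee\otimes\Omega^d$. The complex $\gr_CDR(\V^\vee)$ is dual to $\gr_CDR(\V)$, with values in $\Omega^d[-d]$. Transposing the embedding of Theorem \ref{thm Kostant}, we get
\begin{equation}\label{eq dual BGG}\gr_CH^d_{\dR}(X,\V^\vee)=\bigoplus_{w\in{}^JW}H^{\ell(w)}(X,\W_w'),\end{equation}
where the summand of index $w$ has Hodge weight $n-a_w$. In particular
\[C^nH^d_{\dR}(X,\V)=H^0(X,\W_{w_1}),\qquad C^nH^d_{\dR}(X,\V^\vee)=H^0(X,\W_e').\]
A section $f'$ of $\W'_e$ is cuspidal if it vanishes on the boundary. In that case it defines a class with compact support. For $y\in H^d_{\dR}(X,\V)$, the Poincar\'e pairing $\lan y,f'\ran_{\dR}$ is then the Serre duality pairing of $f'$ with the image of $y$ in $H^d(X,\W_e)$.

Assume now that $Q$ is conjugate to $P_+$. Then $\Fl=G/Q$. Let $X^{\mathrm{ssp}}$ be the inverse image of the base point. It is smooth of dimension zero, and it is the minimal Ekedahl-Oort stratum. At a point $x$ of $X^{\mathrm{ssp}}$, the Kodaira-Spencer isomorphism $\T_x\simeq\Fc(\g/\q)_x$ factors through the usual tangent space. So $x$ is not on the boundary, and this isomorphism is the identification of normal spaces given by $X\ra[Q\backslash\Fl]$. Since the Hodge and conjugate parabolics coincide at $x$, we also have $\Fc(V_U)_x=\W_{e,x}$. Thus $\iota$ gives
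\[(F^\ast\W_{w_1})_x=\Fc(\det\uu^\vee\otimes V_U)_x\simeq\det\T_x\otimes\W_{e,x}=(\W'_{e,x})^\vee.\]
Let $\lan\ ,\ \ran_x$ be the resulting perfect pairing.

\begin{theorem}\label{thm Petersson}
Assume that $Q$ is conjugate to $P_+$. For $f\in H^0(X,\W_{w_1})$ and cuspidal $f'\in H^0(X,\W_e')$, we have
\[\lan\varphi(f),f'\ran_{\dR}=\pm\,\delta_\lambda^{-1}\sum_{x\in X^{\mathrm{ssp}}(\ov\F_p)}\lan F^\ast f(x),f'(x)\ran_x.\]
\end{theorem}
\begin{proof}
By Theorem \ref{thm Gysin} and Remark \ref{rmk strata}, the image of $\varphi(f)$ in $H^d(X,\W_e)$ is the Gysin image of the section $h_{w_1}(F^\ast f)$ of $\det\T\otimes\W_e$ on $X^{\mathrm{ssp}}$. Its Serre pairing with $f'$ is the sum over $x$ of the local pairings of $h_{w_1}(F^\ast f(x))$ with $f'(x)$. Now apply Proposition \ref{prop constant}.
\end{proof}

\subsection{The inverse of Frobenius on holomorphic forms}\label{subsection inverse}
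We drop the assumption on $Q$. For $f\in H^0(X,\W_e')$, decompose $\varphi^{-1}(f)$ according to \eqref{eq dual BGG}:
\[\varphi^{-1}(f)=\sum_wc_w(f),\qquad c_w(f)\in H^{\ell(w)}(X,\W'_w).\]
Let $\Car:F_\ast\Omega^d\ra\Omega^d$ be the Cartier operator. For a vector bundle $\W$, we use the same notation for the induced map $F_\ast(F^\ast\W\otimes\Omega^d)\ra\W\otimes\Omega^d$. Contraction of $\W_e$ with its dual gives a class
\[\bar\kappa_w\cdot f\in H^{\ell(w)}(X,F^\ast\W_w^\vee\otimes\Omega^d).\]

\begin{proposition}\label{prop inverse}
If $d+a_w\leq p-1$, then $c_w(f)=\pm\Car(\bar\kappa_w\cdot f)$.
\end{proposition}
\begin{proof}
Put $\ell=\ell(w)$. Evaluation $V^\vee\otimes V\ra k$ lowers Hodge weights by $m$. Together with the product of forms, it gives a map of complexes of $Q$-modules
\[K^\bullet(V^\vee)_{\leq n}\otimes K^\bullet(V)_{\leq a_w}\lra K^\bullet(k)_{\leq d+a_w}.\]
This map is compatible with the augmentations and with the subcomplexes of $U$-invariants. The target resolves $k$ by our assumption, and $M_w$ lies in $K^\ell(V)_{\leq a_w}$. We apply Theorem \ref{thm Frobenius} to $V^\vee$, $V$ and $k$. It shows that the two composites
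\begin{align*}
\gr_CDR(\V^\vee)\otimes\W_w[-\ell]&\stackrel{\varphi\otimes\varphi}{\lra}F_\ast DR(\V^\vee)\otimes F_\ast DR(\V)\lra F_\ast DR(\Ol_X),\\
\gr_CDR(\V^\vee)\otimes\W_w[-\ell]&\lra\bigoplus_j\Omega^j[-j]\stackrel{\varphi}{\lra}F_\ast DR(\Ol_X)
\end{align*}
agree. Compose them with $\Car:F_\ast DR(\Ol_X)\ra\Omega^d[-d]$. The morphism $\Car\circ\varphi$ is the identity on $\Omega^d[-d]$. It vanishes on $\Omega^j[-j]$ for $j<d$, as there are no negative Ext groups. By adjunction, $c_w(f)$ is therefore obtained, up to sign, by pairing $f$ with $\varphi|_{\W_w[-\ell]}$ and applying $\Car$. The subcomplex $\W_e'[-d]$ of $DR(\V^\vee)$ pairs to zero with $C^1DR(\V)$. So only the projection of $\varphi|_{\W_w[-\ell]}$ to $F_\ast\W_e$ matters, and this is given by Theorem \ref{thm Gysin}.
\end{proof}

Suppose that $Q$ is conjugate to $P_-$, and let $s=s_\alpha$ for a simple root $\alpha\notin J$. Then $S_s$ is the inverse image of a divisor of $\Fl$. Let $Z=\pi(Z_s)$; it is a reduced Cartier divisor in the non-ordinary locus. Here $h_s$ is a map $F^\ast\W_s|_Z\ra\W_e(Z)|_Z$, and the Gysin maps are the connecting homomorphisms of $0\ra\Ol\ra\Ol(Z)\ra\Ol(Z)|_Z\ra0$. If $z$ is a local equation of $Z$, then $\Car(\eta/z)=\Car(z^{p-1}\eta)/z$. So $\Car$ acts compatibly on $\Omega^d$, $\Omega^d(Z)$ and $\Omega^d(Z)|_Z$. Define
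\[R(f)=\Car\big({}^th_s(f|_Z)\big)\in H^0(Z,\W_s'(Z)|_Z).\]

\begin{corollary}\label{cor extension}
The section $R(f)$ extends to a section of $\W'_s(Z)$ on $X$ if and only if $c_s(f)=0$.
\end{corollary}
\begin{proof}
We have $d+a_s\leq n+1\leq p-1$, so Proposition \ref{prop inverse} applies. By Theorem \ref{thm Gysin}, $\bar\kappa_s\cdot f$ is the image of ${}^th_s(f|_Z)$ under the connecting homomorphism. This homomorphism commutes with $\Car$. Hence $\pm c_s(f)$ is the image of $R(f)$ in $H^1(X,\W'_s)$.
\end{proof}

\section{Application to companion forms}

\subsection{Siegel modular forms modulo $p$}
We are now in case (b), with $g\geq2$ and $d=g(g+1)/2$. All the maps above are $\F_p$-linear, and we extend them linearly to a finite coefficient field $\F$. Let $\EE\subset\Hc$ be the Hodge bundle. For a dominant weight $\nu$ of $\GL_g$, let $\EE_\nu$ be the associated bundle. The weights which occur below are $p$-small for $\GL_g$, so the underlying representations are simple. The forms of weight $\nu$ are the elements of $H^0(X,\EE_\nu)\otimes\F$.

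Fix $\kk=(k_1\geq\dots\geq k_g\geq g+1)$ with $\sum_i(k_i-i)\leq p-2$. Let $V$ have highest weight $\lambda$, where $\lambda_i=k_i-g-1$. Then $n=\sum_i(k_i-i)$ and $\lambda$ is $p$-small. The elements $w\in{}^JW$ correspond to the subsets of $\{1,\dots,g\}$, and $a_w$ is the sum of the $k_i-i$ over the subset. The simple reflection $s$ corresponds to $\{g\}$. It is the only $w$ with $a_w=k_g-g$. We put $b=n-a_s$.

We have $s\cdot\lambda=(\lambda_1,\dots,\lambda_{g-1},-\lambda_g-2)$ and $\Omega^d=\det\EE^{g+1}$. The divisor $Z$ is the zero locus of the classical Hasse invariant, so $\Ol(Z)=\det\EE^{p-1}$. Therefore
\[\W_e'=\EE_\kk,\qquad\W'_s(Z)=\EE_{\kk'},\]
with $\kk'$ as in Theorem \ref{thm intro 3}.

Let $\sum_Sa(S)q^S$ be the Fourier expansion of a form $f$ of weight $\kk$ at a cusp. Here $S$ runs through positive semidefinite symmetric matrices, $a(S)$ lies in the representation of highest weight $\kk$, and $a(AS\,{}^t\!A)=A\cdot a(S)$ for $A\in\GL_g(\Z)$ with $A\equiv1$ mod $N$. Let $\pr$ be the projection onto the sum of the weight spaces whose last coordinate takes its minimal value $k_g$. Put
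\begin{equation}\label{eq U}
a'(S)=\sum_{x\in N\Z^{g-1}/pN\Z^{g-1}}\pr\,a(A_xS\,{}^t\!A_x),\qquad A_x=\begin{pmatrix}p\cdot1_{g-1}&0\\x&1\end{pmatrix}.
\end{equation}

\begin{definition}
The form $f$ is weakly ordinary if $a'(S)\neq0$ for some cusp and some $S$.
\end{definition}

On the highest weight coordinate, \eqref{eq U} is the formula for the operator $U_{p,g-1}$ of Hida theory, cf. \cite{Hid} section 3. This operator is invertible on the ordinary part. Hence every ordinary form, meaning a form not killed by Hida's projector, is weakly ordinary.

\subsection{Nonvanishing on the non-ordinary divisor}

\begin{proposition}\label{prop nonvanishing}
If $f$ is weakly ordinary, then $R(f)\neq0$.
\end{proposition}
\begin{proof}
We work over $\ov\F_p$. Assuming $R(f)=0$, we show that all the $a'(S)$ vanish.

\emph{Step 1: the map $h_s$.} Let $D\subset\Hc$ be the conjugate filtration. Consider the open subset of $Z$ on which the Hasse-Witt map $\EE\ra\Hc/D\simeq F^\ast\EE$ has a line bundle $\omega_0=\EE\cap D$ as its kernel. Let $\mathcal{I}\simeq\EE/\omega_0$ be its image. The symplectic pairing gives $F^\ast\EE/\mathcal{I}\simeq\omega_0^{-1}$, and the Kodaira-Spencer map gives $\Ol(Z)|_Z\simeq\omega_0^{-2}$. Put $\lambda'=(\lambda_1,\dots,\lambda_{g-1})$. We claim that ${}^th_s$ is a nonzero constant times the composite
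\begin{equation}\label{eq h}
\begin{split}
\EE_\lambda\twoheadrightarrow(\EE/\omega_0)_{\lambda'}\otimes\omega_0^{\lambda_g}&\simeq\mathcal{I}_{\lambda'}\otimes(F^\ast\EE/\mathcal{I})^{-\lambda_g-2}\otimes\omega_0^{-2}\\
&\hookrightarrow F^\ast\EE_{s\cdot\lambda}\otimes\Ol(Z)|_Z.
\end{split}
\end{equation}

Both maps are pulled back from equivariant maps on a single $Q$-orbit of $\Fl$. So it suffices to compare them at a $T$-fixed point of that orbit. Its stabilizer contains $\GL_{g-1}\times\G_m$, where $\G_m$ has weight $1$ on $\omega_0$ and weight $0$ on $\EE/\omega_0$. The weights of $\G_m$ are $\geq\lambda_g$ on the source of \eqref{eq h}, and $\leq\lambda_g$ on its target. On both sides the part of weight $\lambda_g$ is the simple $\GL_{g-1}$-module of highest weight $\lambda'$ (\cite{Jan} II.2.11). Since $h_s$ is nonzero on this orbit, Schur's lemma proves the claim.

\emph{Step 2: Fourier-Jacobi expansions.} We use a boundary chart with toric rank $g-1$, cf. \cite{FC} III.9 and IV.6. There is a modular curve with universal elliptic curve $E$, an abelian scheme $\mathcal{C}\simeq E^{g-1}$ over it, and a torus torsor $\Xi\ra\mathcal{C}$. The chart is a completion of a torus embedding of $\Xi$. The functions on $\Xi$ are $\bigoplus_\tau\M_\tau$, where $\tau$ runs through a lattice of symmetric matrices of size $g-1$, and the $\M_\tau$ are symmetric rigidified line bundles on $\mathcal{C}$, multiplicative in $\tau$. The chart has the following properties.
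\begin{itemize}
\item $\EE$ is an extension of the trivial bundle of invariant differentials on the toric part by $\omega_E$, compatibly with the Hasse-Witt maps.
\item $H^1_{\dR}(E)$ is the middle graded piece of the weight filtration of $\Hc$, compatibly with the Hodge filtration, Frobenius and the pairing.
\item The Kodaira-Spencer isomorphism $\Sym^2\EE\simeq\Omega^1$ respects the three step filtrations on both sides. On graded pieces it is given, up to constants, by the Kodaira-Spencer map of $E$, the invariant differentials of $\mathcal{C}$, and the invariant differentials of the torus of $\Xi$.
\end{itemize}
The projection $\pr$ is the map from $\EE_\kk$ onto its quotient in which $\omega_E$ occurs to the least power. We define it for $\EE_{\kk'}$ in the same way. Thus $\pr f=\sum_\tau\phi_\tau$, where $\phi_\tau$ is a vector of sections of $\M_\tau\otimes\omega_E^{k_g}$ on $\mathcal{C}$.

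On the chart, $Z$ is the union of the fibers over the supersingular curves $E$. Fix one of them. Then $\omega_0=\omega_E$ and $F^\ast\EE=\mathcal{I}\oplus F^\ast\omega_0$. So $F^\ast\pr$ is an isomorphism on the image of \eqref{eq h}. By the three properties above, all the identifications used are constant on this fiber. Let $\eta_{\mathcal{C}}$ be an invariant volume form on $\mathcal{C}_E$, and let $\eta$ be its product with the invariant volume form of the torus. The operator induced by $\Car$ on $\Omega^d(Z)|_Z$ is the Cartier operator of $Z$, since $\Car$ commutes with residues. Hence, up to constant invertible linear maps,
\[\pr\,R(f)=\Car\Big(\sum_\tau\phi_\tau\,\eta\Big).\]
The Cartier operator kills the terms with $\tau$ not divisible by $p$. On the term of index $p\tau$ it is the trace map of the Frobenius of $\mathcal{C}_E$, where we use $\M_{p\tau}=F^\ast\M_\tau$. So our assumption gives
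\begin{equation}\label{eq trace}\Tr_F(\phi_{p\tau}\,\eta_{\mathcal{C}})=0\quad\text{on }\mathcal{C}_E,\text{ for all }\tau\text{ and all supersingular }E.\end{equation}

\emph{Step 3: the trace of multiplication by $p$.} We have $[p]^\ast\M_\tau=\M_{p^2\tau}$. Over the whole modular curve, define a vector $\psi_\tau$ of sections of $\M_\tau\otimes\omega_E^{k_g}$ by
\[\psi_\tau\,\eta_{\mathcal{C}}=\Tr_{[p]}(\phi_{p^2\tau}\,\eta_{\mathcal{C}}).\]
Here $\Tr_{[p]}$ is the duality trace on relative volume forms. It commutes with base change, and $\psi_\tau$ does not depend on the local choice of $\eta_{\mathcal{C}}$.

The map $[p]$ is the relative Frobenius followed by the Verschiebung. The pullback of $\M_\tau$ by the Verschiebung is the Frobenius twist of $\M_{p\tau}$. Indeed their ratio is symmetric and killed by Frobenius pullback, so it is killed by $2$ and by $p$. By transitivity of traces, \eqref{eq trace} shows that $\psi_\tau$ vanishes on all supersingular fibers.

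Over the Tate curve, Frobenius is induced by the $p$-th power map of $\G_m^{g-1}$. Its trace sends $\sum_rc_rz^r\,d\log z$ to $\sum_rc_{pr}z^r\,d\log z$. The Verschiebung is \'etale, and its trace is the sum over translations by periods modulo their $p$-th powers. It follows that the Fourier coefficients of $\psi_\tau$ are the $a'(S)$ of \eqref{eq U}, for the matrices $S$ with upper left block $\tau$. In particular, at every cusp they are supported on semidefinite $S$.

Now restrict $\psi_\tau$ to a torsion section of $\mathcal{C}$ of order prime to $p$. After raising the prime to $p$ level, $\M_\tau$ is trivial along this section. We get a vector of elliptic modular forms of weight $k_g$. They are holomorphic at the cusps, since the exponents in their $q$-expansions are values of the semidefinite forms $S$. They vanish at all supersingular points, so they are divisible by the Hasse invariant. But $g\geq2$ implies $k_g\leq n<p-1$, so they are zero. These torsion sections are dense in $\mathcal{C}$. Hence $\psi_\tau=0$ for all $\tau$ and all charts, and all the $a'(S)$ vanish.
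\end{proof}

\subsection{Companion forms}
We use the covariant Fontaine-Laffaille functor on modules with weights in $[0,p-2]$, cf. \cite{FL}. It is exact and fully faithful, and its essential image is stable under subquotients. A module has the single weight $a$ if and only if inertia acts by $\varepsilon^{-a}$ on the associated representation. By Faltings' comparison theorem (\cite{Fal} Theorem 5.3, see also \cite{MT} section 6), this functor takes $H^d_{\dR}(X,\V^\vee)$ to the corresponding mod $p$ \'etale cohomology of the Siegel variety over $\ov\Q_p$.

\begin{theorem}\label{thm companion}
Let $f$ be a weakly ordinary form of weight $\kk$ which is an eigenform for the Hecke operators prime to $Np$.
\begin{enumerate}
\item The section $R(f)$ of $\EE_{\kk'}|_Z$ is nonzero. If a Hecke operator of similitude $\nu$ acts on $f$ by $t$, then it acts on $R(f)$ by $\nu^{g-k_g}t$.
\item $R(f)$ is the restriction of a form of weight $\kk'$ if and only if $c_s(f)=0$. In that case the eigenvalues in (1) are those of an eigenform of weight $\kk'$ and level $N$.
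\item Let $H\subset H^d_{\dR}(X,\V^\vee)\otimes\F$ be a Fontaine-Laffaille submodule containing $f$, with Galois representation $\ov r$. Suppose that $\ov r$ has a subrepresentation $\ov r{}'$ with weights $<b$, such that inertia acts on $\ov r/\ov r{}'$ by a direct sum of copies of $\varepsilon^{-n}$ and $\varepsilon^{-b}$. Then $c_s(f)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), the nonvanishing is Proposition \ref{prop nonvanishing}. Sections on $X$ or on $Z$ are determined by their restrictions to the complement of the boundary. There the Hecke correspondences are finite \'etale, and they identify the two pullbacks of the $F$-gauge. The maps $h_s$ and $\Car$ commute with \'etale pullback and trace. So $R$ is equivariant for the natural actions on $\W_e'$ and $\W_s'(Z)$. The modules $M_e$ and $M_s$ have the same central character, while the sum of the entries of $s\cdot\lambda$ is that of $\lambda$ minus $2(k_g-g)$. The identifications of $\W'_e$ and $\W'_s$ with bundles built from $\EE$ therefore differ by the $(k_g-g)$-th power of the similitude. The Hasse invariant is compatible with isogenies of degree prime to $p$, so the twist by $Z$ contributes nothing more. This gives the eigenvalues.

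The first assertion of (2) is Corollary \ref{cor extension}. If it holds, the eigenvalues of $R(f)$ occur in a quotient of the finite dimensional space of forms of weight $\kk'$. As the Hecke algebra is commutative, they occur in that space.

For (3), let $H'\subset H$ correspond to $\ov r{}'$. Since $0<n-b<p-1$, the characters $\varepsilon^{-n}$ and $\varepsilon^{-b}$ are distinct on inertia. So $\ov r/\ov r{}'$ is the direct sum of its two isotypic parts as a Galois representation. Hence $H/H'=H_n\oplus H_b$ as Fontaine-Laffaille modules, where $H_a$ has the single weight $a$. As $f\in C^n$, its image lies in $H_n$. The component of $\varphi^{-1}(f)$ in $\gr_C^bH$ therefore maps to zero in $\gr_C^b(H/H')$. But $\gr_C^bH'=0$, so this component is zero. Since $s$ is the only $w$ with $n-a_w=b$, this component is $c_s(f)$.
\end{proof}

\end{document}
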